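\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\Area}{\operatorname{Area}}

\title[Traces of Sobolev mappings]{Traces of Sobolev mappings to arbitrary subsets of metric measure spaces}
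\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\in(1,\infty)$, let $X$ be a complete doubling metric measure space with a $(1,p)$-Poincar\'e inequality, and let $Y$ be a complete metric space. We describe the traces of Sobolev mappings $X\to Y$ to arbitrary sets $S\subset X$ by an explicit functional of the distances $d_Y(f(x),f(y))$, and we determine exactly the targets for which this description is valid. They are the spaces in which Sobolev spheres of dimension at most $p-1$ have Sobolev fillings of comparable energy. For $p<2$ these are the quasiconvex spaces, and for $p=2$ the quasiconvex spaces with a quadratic isoperimetric inequality. No compactness, dimension or curvature condition is imposed on $Y$. The proof rests on a structure theorem: every Sobolev mapping on $X$ is Lipschitz in a conformal metric of comparable energy and bounded Nagata dimension.
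\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

First-order calculus on metric measure spaces applies to mappings whose target is again a metric space \cite{HKST,KS}. Such mappings are the unknowns in the Dirichlet and Plateau problems, and before minimizing one has to know which data admit a competitor of finite energy. This is the \emph{trace problem}. For real-valued functions it has been studied on more and more irregular sets, up to the lower content regular sets of Tyulenev \cite{T23}. For mappings there is a second difficulty, since averages of the data need not lie in the target. In this paper we allow arbitrary sets, and we find the exact condition on the target under which the second difficulty can be overcome.

Let $p\in(1,\infty)$. We call $X=(X,d,\mu)$ \emph{$p$-admissible} if $(X,d)$ is a complete metric space with more than one point, $\mu$ is a Borel regular measure that is positive and finite on balls, and
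\begin{itemize}
\item[A)] $\mu$ is doubling;
\item[B)] $X$ supports a weak $(1,p)$-Poincar\'e inequality.
\end{itemize}
This is the scale-invariant form of the hypotheses of \cite{T23}. The constants in A) and B) are the \emph{data} of $X$.

Let $Y$ be a metric space. A Borel function $g:X\to[0,\infty]$ is an \emph{upper gradient} of $u:X\to Y$ if $d_Y(u(x),u(y))\le\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ with endpoints $x,y$. The \emph{energy} of $u$ is
\[
\cE_p(u):=\inf\{\|g\|_p:\ g\text{ is an upper gradient of }u\}.
\]

\medskip
\textbf{Statement of the problem.} For a set $S\subset X$ and a mapping $f:S\to Y$ put
\[
\cT_p(f):=\inf\{\cE_p(u):\ u:X\to Y,\ u|_S=f\}\in[0,\infty].
\]
It makes no difference whether $u=f$ is required everywhere on $S$ or outside a set of $p$-capacity zero (Remark \ref{rem:rep}). Thus $\cT_p$ is the homogeneous, $Y$-valued version of the sharp trace norm of \cite{T23}.

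\begin{problem}[\textbf{The trace problem for mappings}]\label{prob}
Let $X$ be $p$-admissible, let $S\subset X$, and let $Y$ be a complete metric space.
\begin{itemize}
\item[(\textbf{Q}1)] Which mappings $f:S\to Y$ have an extension $X\to Y$ of finite energy?
\item[(\textbf{Q}2)] Compute $\cT_p(f)$, up to constant factors, from the distances $d_Y(f(x),f(y))$, $x,y\in S$.
\item[(\textbf{Q}3)] For which $Y$ is $\cT_p(f)$ comparable to the least energy of an extension that may leave $Y$ and take values in a larger space?
\end{itemize}
\end{problem}

\textbf{Previously known results.} We begin with $Y=\R$.
\begin{itemize}
\item[(\textbf{R}.1.1)] For $X=\R^n$ and $p>n$, Shvartsman \cite{Sh09,Sh17} described the traces to all closed sets.
\item[(\textbf{R}.1.2)] For $p\le n$, thick sets were treated in \cite{TV}, and lower content regular subsets of metric measure spaces in \cite{T23}. For general compact sets, \cite{T21} gives a description with a loss in the exponent. The recent papers \cite{Ch26,T26} on related spaces also assume thickness or Ahlfors--David regularity.
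\end{itemize}
For other targets the closest results are the following.
\begin{itemize}
\item[(\textbf{R}.2.1)] Let $Y\subset\R^N$ be a compact $(\lfloor p\rfloor-1)$-connected manifold. Hardt and Lin \cite{HL} showed that an $\R^N$-valued extension can be pushed back into $Y$ by a generic singular projection. Van Schaftingen \cite{VS} determined the compact manifolds for which all data on a smooth boundary extend. These arguments use the compactness and finite dimension of $Y$.
\item[(\textbf{R}.2.2)] Banach-valued mappings were extended from sets with a measure density condition in \cite{GBIZ}.
\item[(\textbf{R}.2.3)] For Lipschitz mappings, Lang and Schlichenmaier \cite{LS} proved extension theorems in terms of Nagata dimension and Lipschitz connectivity. Lytchak, Wenger and Young \cite{LWY} related the extension of loops to the quadratic isoperimetric inequality.
\end{itemize}

\textbf{Aims of the paper.} We answer (\textbf{Q}3) by a necessary and sufficient condition. For all targets satisfying it we answer (\textbf{Q}1) and (\textbf{Q}2), with no assumption on $S$. For $p<2$ we describe the traces for every complete target. We do not treat $p=1$ or spaces that are only locally doubling, and for $p\ge2$ we do not describe the traces when the condition fails.

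\medskip
\textbf{Statements of the main results.} Balls are open, and $g_B$ is the $\mu$-average of $g$ over $B$. For a Borel function $g:X\to[0,\infty]$ put
\begin{equation}\label{eq:rho}
I_g(x,r):=\int_0^r g_{B(x,t)}\,dt,\qquad \rho_g(x,y):=I_g(x,d(x,y))+I_g(y,d(x,y)).
\end{equation}
In $\R^n$, $I_g$ is a truncated Riesz potential. Let $d_g(x,y)$ be the infimum of $\int_\gamma g\,ds$ over all rectifiable curves from $x$ to $y$. A mapping with upper gradient $g$ is $1$-Lipschitz with respect to $d_g$.

A metric space has the \emph{Nagata property} $\mathrm N(n,c)$ if for every $s>0$ it has a partition into sets of diameter at most $cs$ such that every set of diameter at most $s$ meets at most $n$ of them. Its Nagata dimension is then less than $n$.

\emph{The first main result} concerns the domain alone.

\begin{theorem}\label{th:metric}
Let $X$ be $p$-admissible, and let $g\ge0$ be a Borel function with $0<\|g\|_p<\infty$. There is a Borel function $\omega$, with $\omega\ge g$ everywhere and $\|\omega\|_p\le2\|g\|_p$, such that:
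\begin{itemize}
\item[(1)] $C^{-1}\rho_\omega(x,y)\le d_\omega(x,y)\le C\rho_\omega(x,y)$ for all $x,y\in X$;
\item[(2)] the set $X_\omega:=\{x:I_\omega(x,1)<\infty\}$ has full measure, and $(X_\omega,d_\omega)$ is a separable metric space with the property $\mathrm N(n,c)$.
\end{itemize}
The constants $C,n,c$ depend only on $p$ and the data of $X$.
\end{theorem}

The metric $d_\omega$ is in general not doubling, and it may be infinite between some points of $X$. We now introduce the trace functional
\begin{equation}\label{eq:N}
\cN_p(f):=\inf\{\|g\|_p:\ g\ge0,\ d_Y(f(x),f(y))\le\rho_g(x,y)\ \text{ for all }x,y\in S\}
\end{equation}
and the condition on the target. Let $\mathbb B^j$ be the closed ball of radius $2$ in $\R^j$, and let $\Sph^{j-1}$ be the unit sphere.

\begin{definition}\label{def:F}
A metric space $Y$ has the \emph{filling property} $(\mathrm F_p)$ with constant $K$ if:
\begin{itemize}
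\item[(\textbf{F}1)] any two points $y,y'\in Y$ are joined by a curve of length at most $Kd_Y(y,y')$, that is, $Y$ is quasiconvex;
\item[(\textbf{F}2)] for every integer $j$ with $2\le j\le p$ and every $\varphi:\Sph^{j-1}\to Y$ of finite energy, there is $\Phi:\mathbb B^j\to Y$ with $\Phi(x)=\varphi(x/|x|)$ for $1\le|x|\le2$ and $\cE_p(\Phi)\le K\cE_p(\varphi)$.
\end{itemize}
\end{definition}

\emph{The second main result} is the solution of Problem \ref{prob}.

\begin{theorem}\label{th:main}
Let $p\in(1,\infty)$. For every $p$-admissible $X$, every $S\subset X$ and every mapping $f$ of $S$ into a metric space,
\begin{equation}\label{eq:direct}
\cN_p(f)\le C\,\cT_p(f),
\end{equation}
where $C$ depends only on $p$ and the data of $X$. For a complete metric space $Y$ the following conditions are equivalent.
\begin{itemize}
\item[(i)] For every $p$-admissible $X$ there is $C$ such that $\cT_p(f)\le C\cN_p(f)$ for all $S\subset X$ and all $f:S\to Y$.
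\item[(ii)] For some $n\ge\lfloor p\rfloor$ there is $C$ such that $\cT_p(f)\le C\cN_p(f)$ for all compact $S\subset\R^n$ and all $f:S\to Y$.
\item[(iii)] $Y$ has the property $(\mathrm F_p)$.
\item[(iv)] For every $p$-admissible $X$ there is $C$ with the following property. If $Z$ is a metric space containing $Y$, $u:X\to Z$ and $\cE_p(u)<E<\infty$, then there is $v:X\to Y$ such that
\[
v=u\ \text{ on }u^{-1}(Y),\qquad \cE_p(v)\le CE,\qquad \|d_Z(u,v)\|_p\le C\|\dist(u,Y)\|_p.
\]
\end{itemize}
Under {\rm(iii)}, the constants in {\rm(i)} and {\rm(iv)} depend only on $p$, $K$ and the data of $X$.
\end{theorem}

Condition (iv) is the Hardt--Lin projection theorem for an arbitrary pair $Y\subset Z$. Its last inequality shows that if $d_Z(u,y_0)\in L_p$ for some $y_0\in Y$, then also $d_Y(v,y_0)\in L_p$.

\emph{The third main result} gives the geometric meaning of $(\mathrm F_p)$. Recall that $Y$ is \emph{Lipschitz $k$-connected} if there is $K$ such that, for $0\le i\le k$, every $L$-Lipschitz mapping $\Sph^i\to Y$ has a $KL$-Lipschitz extension to the unit ball. Following \cite{LW}, $Y$ has a \emph{quadratic isoperimetric inequality} if every Lipschitz loop of length $\ell$ is the trace of a $W^{1,2}$-disc of area at most $C\ell^2$.

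\begin{theorem}\label{th:geom}
Let $Y$ be a complete metric space.
\begin{itemize}
\item[(1)] If $Y$ is Lipschitz $(\lfloor p\rfloor-1)$-connected, or has $(\mathrm F_P)$ for some $P>p$, then it has $(\mathrm F_p)$.
\item[(2)] $Y$ has $(\mathrm F_2)$ if and only if it is quasiconvex and has a quadratic isoperimetric inequality.
\item[(3)] Let $p<2$ and let $X$ be $p$-admissible. With no further assumption on $Y$, $\cT_p(f)$ is comparable to the functional \eqref{eq:N} computed with the induced length distance of $Y$ in place of $d_Y$.
\end{itemize}
\end{theorem}

\emph{The fourth main result} removes the auxiliary function $g$ from \eqref{eq:N}. Put
\[
\kappa(z;x,y):=\int_0^{d(x,y)}\Bigl(\frac{\chi_{B(x,r)}(z)}{\mu(B(x,r))}+\frac{\chi_{B(y,r)}(z)}{\mu(B(y,r))}\Bigr)\,dr.
\]

\begin{theorem}\label{th:dual}
Let $X$ be $p$-admissible, $S$ Borel, $Y$ separable and $f:S\to Y$ Borel. Then
\[
\cN_p(f)=\sup_\pi\int_{S\times S}d_Y(f(x),f(y))\,d\pi(x,y),
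\]
where $\pi$ runs over the finite Borel measures on $S\times S$ with $\bigl\|\int\kappa(\,\cdot\,;x,y)\,d\pi(x,y)\bigr\|_{p/(p-1)}\le1$.
\end{theorem}

\textbf{The main ideas and their sources.}
\begin{itemize}
\item For $p>n$, Shvartsman \cite{Sh17} represented the Sobolev space on $\R^n$ as a union of Lipschitz spaces for metrics generated by $A_1$ weights. We use such metrics for all $p>1$. For $Y=\R$ or $\ell_\infty$, part (1) of Theorem \ref{th:metric} and McShane's lemma already give (i). Other targets need part (2), which we believe to be new.
\item The Whitney-type cover and the passage to its nerve follow \cite{LS}. We fill the nerve only up to dimension $\lfloor p\rfloor$, and only by Sobolev mappings.
\item We reach this skeleton by a random projection. The averaging goes back to Federer and Fleming \cite{FF} and to \cite{HL}, but here it takes place on the side of the domain, so the dimension of $Y$ plays no role. Randomly shifted distance functions are familiar from graph partitioning \cite{MPX}.
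\item The proof of Theorem \ref{th:geom}(2) is a version of Morrey's $\varepsilon$-conformality argument; compare \cite{FW,LWY}.
\end{itemize}

\textbf{Organization of the paper.}
\begin{itemize}
\item Section 2 collects the known facts that we use.
\item Section 3 proves Theorem \ref{th:metric}.
\item Sections 4 and 5 prove a retraction theorem for Lipschitz mappings on spaces with the Nagata property.
\item Section 6 treats the quadratic isoperimetric inequality.
\item Section 7 contains the proofs of Theorems \ref{th:main}--\ref{th:dual}, and Section 8 contains examples.
\end{itemize}

\section{Preliminaries}

The letter $C$ denotes constants that may change from line to line, and $a\approx b$ means $C^{-1}a\le b\le Ca$.

\subsection{Geometric analysis background}
Let $X$ be $p$-admissible. Then closed balls are compact. By the theorem of Keith and Zhong \cite{KZ}, $X$ supports a weak $(1,q)$-Poincar\'e inequality for some $q\in[1,p)$ depending only on $p$ and the data. We fix this $q$. The uncentred maximal operator $\cM$ is bounded on $L_{p/q}(X)$.

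\begin{proposition}\label{prop:keith}
For every Borel function $h:X\to[0,\infty]$ and all distinct $x,y\in X$,
\[
d_h(x,y)\le C\,d(x,y)\bigl(\cM(h^q)(x)+\cM(h^q)(y)\bigr)^{1/q}.
\]
\end{proposition}

\begin{proof}
Let $\mu_{xy}$ be the measure with density $\sum_{a\in\{x,y\}}d(a,z)/\mu(B(a,d(a,z)))$ with respect to $\mu$ on $B(x,Cd(x,y))\cup B(y,Cd(x,y))$. Keith \cite[Theorem 2]{K} proved that the family of curves from $x$ to $y$ has $q$-modulus at least $C^{-1}d(x,y)^{1-q}$ with respect to $\mu_{xy}$. If $0<t<d_h(x,y)$, then $h/t$ is admissible for this family. Hence $t^q\le Cd(x,y)^{q-1}\int h^q\,d\mu_{xy}$. Summation over dyadic annuli bounds the last integral by $Cd(x,y)(\cM(h^q)(x)+\cM(h^q)(y))$.
\end{proof}

We also need the adjacent dyadic systems of Hyt\"onen and Kairema \cite[Section 4]{HK}.

\begin{proposition}\label{prop:HK}
There are $\delta\in(0,1)$, $N\in\mathbb N$, $C>0$, depending only on the doubling constant, and countable partitions $\cD^i_k$ of $X$, $1\le i\le N$, $k\in\mathbb Z$, such that:
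\begin{itemize}
\item[(1)] $\cD^i_{k+1}$ refines $\cD^i_k$, and each $Q\in\cD^i_k$ lies in a ball $B(z_Q,C\delta^k)$;
\item[(2)] each ball of radius $r$ lies in some $Q\in\cD^i_k$ with $\delta^k\le Cr$.
\end{itemize}
\end{proposition}

\subsection{Sobolev mappings and their traces}
We use two elementary rules, valid on any metric space. Here $\lip\Psi$ is the pointwise Lipschitz constant of $\Psi$.
\begin{itemize}
\item[(\textbf{U}1)] A Borel function that is an upper gradient of $u$ on each member of an open cover is an upper gradient of $u$.
\item[(\textbf{U}2)] If $h$ is an upper gradient of $G$, $\Psi$ is locally Lipschitz and $\ell$ is a positive Borel function with $\lip\Psi\le\ell$, then $\ell\cdot(h\circ\Psi)$ is an upper gradient of $G\circ\Psi$.
\end{itemize}

\begin{remark}\label{rem:rep}
Let $u$ have an upper gradient $g\in L_p$. By Proposition \ref{prop:keith}, $u$ is Lipschitz on each set $\{\cM(g^q)\le t\}$. Thus it is measurable, essentially separably valued and locally $p$-integrable, so it is locally a Newtonian mapping in the sense of \cite{HKST}. Two such mappings that agree almost everywhere on an open set agree there outside a set of $p$-capacity zero. Changing a mapping on a set of $p$-capacity zero does not change $\cE_p$. See \cite[Chapters 6, 7]{HKST}.
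\end{remark}

\section{Conformal metrics generated by $A_1$ weights}

In this section the following are fixed:
\begin{itemize}
\item[(\textbf{D.3.1})] a $p$-admissible space $X$;
\item[(\textbf{D.3.2})] a Borel function $g\ge0$ with $0<\|g\|_p<\infty$.
\end{itemize}
Constants depend only on $p$ and the data of $X$.

\subsection{The weight and its distance}
Let $A\ge1$ be twice the norm of $\cM$ on $L_{p/q}$. Following Rubio de Francia, define $\omega$ by
\[
\omega^q:=\sum_{k=0}^\infty A^{-k}\cM^k(g^q).
\]
Then $\omega\ge g$ and $\cM(\omega^q)\le A\omega^q$ at every point, and $\|\omega\|_p\le2\|g\|_p$. In particular,
\begin{equation}\label{eq:A1}
0<\omega_B\le A\inf_B\omega\quad\text{for every ball }B.
\end{equation}
By \eqref{eq:A1} and doubling, the averages of $\omega$ over two balls are comparable when their radii are comparable and the distance of their centres is at most a fixed multiple of the radii. Write $I:=I_\omega$. For all $x,y\in X$, $r>0$ and $\lambda\ge1$ we obtain
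\begin{equation}\label{eq:I}
I(x,\lambda r)\le A\lambda\,I(x,r),\qquad I(y,r)\le I(y,d(x,y))+C\,I(x,r).
\end{equation}
Moreover, Proposition \ref{prop:keith} gives
\begin{equation}\label{eq:haj}
d_\omega(x,y)\le C\,d(x,y)(\omega(x)+\omega(y)).
\end{equation}

\begin{lemma}\label{lem:dist}
We have $d_\omega(x,y)\approx\rho_\omega(x,y)$ for all $x,y\in X$.
\end{lemma}

\begin{proof}
Let $R:=d(x,y)>0$.

\emph{Step 1.} If $d(x,z)=r>0$, then $\omega(z)\ge A^{-1}\omega_{B(x,2r)}\ge C^{-1}\omega_{B(x,r)}$. Along a curve $\gamma$ from $x$ to $y$, the function $d(x,\cdot)$ is $1$-Lipschitz in arc length and takes all values in $[0,R]$. Hence $\int_\gamma\omega\,ds\ge C^{-1}I(x,R)$. By symmetry, $\rho_\omega(x,y)\le Cd_\omega(x,y)$.

\emph{Step 2.} Suppose that $\rho_\omega(x,y)<\infty$. For $k\ge0$ choose $z_k\in B(x,2^{-k}R)$ with $\omega(z_k)\le\omega_{B(x,2^{-k}R)}$. By \eqref{eq:haj},
\[
\sum_{k\ge0}d_\omega(z_k,z_{k+1})\le C\sum_{k\ge0}2^{-k}R\,\omega_{B(x,2^{-k}R)}\le C\,I(x,R).
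\]
Join $z_k$ to $z_{k+1}$ by a curve $\gamma_k$ with $\int_{\gamma_k}\omega\,ds\le d_\omega(z_k,z_{k+1})+\varepsilon2^{-k}$. By \eqref{eq:A1}, $\omega\ge c_0>0$ on $B(x,2R)$. For large $k$ we have $\int_{\gamma_k}\omega\,ds<c_0R$, so $\gamma_k$ stays in $B(x,2R)$ and has length at most $c_0^{-1}\int_{\gamma_k}\omega\,ds$. The $\gamma_k$ therefore concatenate to a rectifiable curve ending at $x$. Consequently,
\begin{equation}\label{eq:dense}
d_\omega(z_0,x)\le C\,I(x,R)\qquad\text{and}\qquad d_\omega(z_k,x)\to0.
\end{equation}
In the same way we find $z_0'\in B(y,R)$ with $\omega(z_0')\le\omega_{B(y,R)}$ and $d_\omega(z_0',y)\le CI(y,R)$. Finally, $d_\omega(z_0,z_0')\le C\rho_\omega(x,y)$ by \eqref{eq:haj}.
\end{proof}

\begin{remark}\label{rem:M}
By Lemma \ref{lem:dist}, $d_\omega$ is a metric on $X_\omega$, and
\begin{equation}\label{eq:curves}
\text{every nonconstant rectifiable curve with }\int_\gamma\omega\,ds<\infty\text{ lies in }X_\omega.
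\end{equation}
The set $X^0:=\{\omega<\infty\}$ has full measure. It lies in $X_\omega$ by \eqref{eq:A1}, and it is $d_\omega$-dense there by \eqref{eq:dense}. By \eqref{eq:haj}, the inclusion $(X^0,d)\to(X_\omega,d_\omega)$ is Lipschitz on each set $\{\omega\le t\}$. Hence this inclusion is Borel, and $(X_\omega,d_\omega)$ is separable.
\end{remark}

\subsection{Proof of Theorem \ref{th:metric}}
The next lemma is the well-known fact that trees have Nagata dimension at most one; compare \cite{LS}.

\begin{lemma}\label{lem:tree}
Let $\cD$ be a countable indexed family of subsets of a set, any two of which are nested or disjoint. Let $a(Q)\ge0$, and put
\[
t(x,y):=\sum_{Q\in\cD}a(Q)\,|\chi_Q(x)-\chi_Q(y)|\in[0,\infty].
\]
For every $s>0$ there is a partition into sets of $t$-diameter at most $4s$ such that every set of $t$-diameter less than $s$ meets at most two of them.
\end{lemma}

\begin{proof}
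We may work in one class of points at finite mutual distance. Fix a point $o$ in it, and replace each $Q$ containing $o$ by its complement. This does not change $t$, and the sets remain nested or disjoint. Put $\langle x,y\rangle:=\sum_{Q\ni x,y}a(Q)$ and $|x|:=\langle x,x\rangle=t(x,o)$. Then $t(x,y)=|x|+|y|-2\langle x,y\rangle$. The sets containing $y$ form a chain, so $\langle x,z\rangle\ge\min\{\langle x,y\rangle,\langle y,z\rangle\}$.

On each layer $\{ls\le|x|<(l+1)s\}$ the relation $\langle x,y\rangle\ge(l-1)s$ is therefore an equivalence. Its classes have diameter at most $4s$. Two points of one layer at distance less than $s$ are equivalent, and a set of diameter less than $s$ meets at most two layers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:metric}]
In view of Lemma \ref{lem:dist} and Remark \ref{rem:M}, only the Nagata property is left. For $Q\in\cD^i_k$ put $a(Q):=\delta^k\omega_{B(z_Q,\delta^k)}$; cubes of different generations are counted as different. Let $t_i$ be the distance of Lemma \ref{lem:tree} for the family $\bigcup_k\cD^i_k$. If $Q^i_k(x)$ is the cube of $\cD^i_k$ containing $x$, then
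\begin{equation}\label{eq:chain}
\sum_{k\ge k_0}a(Q^i_k(x))\approx I(x,\delta^{k_0}).
\end{equation}

\emph{Step 1.} The cubes $Q^i_k(x)$ and $Q^i_k(y)$ separate $x$ from $y$ as soon as $2C\delta^k<d(x,y)$. By \eqref{eq:chain}, \eqref{eq:I} and Lemma \ref{lem:dist},
\begin{equation}\label{eq:dt}
d_\omega\le C\,t_i\quad\text{for every }i.
\end{equation}

\emph{Step 2.} We claim that for every $x\in X_\omega$ and $s>0$ there is $i$ such that
\begin{equation}\label{eq:pad}
t_i(x,y)\le C_0s\quad\text{whenever }d_\omega(x,y)\le s.
\end{equation}
Let $D:=\{y:d_\omega(x,y)\le s\}$ and $r:=\sup_{y\in D}d(x,y)$. We may assume $r>0$. Lemma \ref{lem:dist} gives $I(x,r)\le Cs$ and $I(y,d(x,y))\le Cs$ for $y\in D$. By \eqref{eq:I}, it follows that $I(y,r)\le Cs$ for all $y\in D$.

If $r=\infty$, then \eqref{eq:chain} gives \eqref{eq:pad} for every $i$. If $r<\infty$, choose $Q\in\cD^i_k$ containing $B(x,2r)$, with $\delta^k\le Cr$. For $y\in D$, only cubes of generations greater than $k$ separate $x$ from $y$. Hence $t_i(x,y)\le C(I(x,Cr)+I(y,Cr))\le Cs$.

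\emph{Step 3.} Fix $s>0$. Let $M_i$ be the set of $x\in X_\omega$ for which $i$ is the first index satisfying \eqref{eq:pad}. Intersect $M_i$ with the partition given by Lemma \ref{lem:tree} for $t_i$ at the scale $3C_0s$. Together these sets form a partition of $X_\omega$, and by \eqref{eq:dt} their $d_\omega$-diameters are at most $Cs$.

A set of $d_\omega$-diameter at most $s$ that meets $M_i$ has $t_i$-diameter at most $2C_0s$, by \eqref{eq:pad}. It therefore meets at most two pieces of $M_i$, and at most $2N$ pieces in all.
\end{proof}

\section{Sobolev fillings of simplicial complexes}

In this section the following are fixed:
\begin{itemize}
\item[(\textbf{D.4.1})] $p\in(1,\infty)$, $m:=\lfloor p\rfloor$, and a metric space $Y$ with the property $(\mathrm F_p)$;
\item[(\textbf{D.4.2})] a simplicial complex $\Sigma$ of dimension at most $m$ with countable vertex set $\mathcal A$;
\item[(\textbf{D.4.3})] points $y_\alpha\in Y$ and numbers $r_\alpha>0$, $\alpha\in\mathcal A$, such that $d_Y(y_\alpha,y_\beta)\le L\max\{r_\alpha,r_\beta\}$ for every edge $\{\alpha,\beta\}$.
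\end{itemize}
We realize $\Sigma$ in $\ell_1(\mathcal A)$ with vertices $e_\alpha$, and identify a simplex with its set of vertices. For a simplex $\sigma$, let $\lambda_\sigma$ be the normalized Lebesgue measure on $\sigma$, and put $r_\sigma:=\max_{\alpha\in\sigma}r_\alpha$. Constants depend only on $p$, $K$ and $L$.

\begin{lemma}\label{lem:fill}
There are a mapping $G:\Sigma\to Y$ and Borel functions $h,k:\Sigma\to[0,\infty]$ such that:
\begin{itemize}
\item[(1)] $h$ is an upper gradient of $G$;
\item[(2)] $d_Y(G(z),y_\alpha)\le k(z)$ whenever $z_\alpha>0$;
\item[(3)] $\int_\sigma(h+k)^p\,d\lambda_\sigma\le Cr_\sigma^p$ for every simplex $\sigma$ of any dimension.
\end{itemize}
\end{lemma}

\begin{proof}
By induction on $j\le m$ we define $G$ on the $j$-skeleton $\Sigma_j$, together with an upper gradient $h_j$ of $G|_{\Sigma_j}$ and a number $\varepsilon_j>0$, so that
\begin{equation}\label{eq:ind}
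\int_\sigma h_j^p\,d\lambda_\sigma\le Cr_\sigma^p\quad(\sigma\subset\Sigma_j),\qquad h_j(z)=0\ \text{ if }\max_\alpha z_\alpha\ge1-\varepsilon_j.
\end{equation}
We start with $G(e_\alpha):=y_\alpha$, $h_0:=0$ and $\varepsilon_0:=1/2$. Let $j\ge1$.

\emph{Step 1.} For $z\in\Sigma_j$ let $z_*$ be its $(j+1)$-st largest coordinate, and put
\[
\theta(z):=1-(j+1)z_*,\qquad \Pi(z)_\alpha:=\frac{(z_\alpha-z_*)_+}{\theta(z)}\quad\text{if }\theta(z)>0.
\]
On $\Sigma_{j-1}$ we have $\theta=1$, and $\Pi$ is the identity. On a $j$-simplex, $\Pi$ is the radial projection from the barycentre to the boundary. The functions $\theta$ and $z\mapsto((z_\alpha-z_*)_+)_\alpha$ are Lipschitz on $\Sigma_j$. Hence $\Pi$ is $C$-Lipschitz on the open set $\{\theta>1/2\}$.

\emph{Step 2.} Let $\sigma$ be a $j$-simplex. Choose a $C$-bi-Lipschitz homeomorphism $\vartheta:\partial\sigma\to\Sph^{j-1}$. Then $b_\sigma(z):=2\theta(z)\vartheta(\Pi(z))$ is a $C$-bi-Lipschitz homeomorphism of $\sigma$ onto $\mathbb B^j$.

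Put $\varphi:=G\circ\vartheta^{-1}$. If $j\ge2$, then $\cE_p(\varphi)\le Cr_\sigma$ by the induction hypothesis, and we apply (\textbf{F}2). If $j=1$, we apply (\textbf{F}1) and (\textbf{D.4.3}). In both cases we get $\Phi_\sigma:\mathbb B^j\to Y$, equal to $\varphi(x/|x|)$ for $|x|\ge1$, with an upper gradient $H_\sigma$ such that $\|H_\sigma\|_p\le Cr_\sigma$. Define $G:=\Phi_\sigma\circ b_\sigma$ on $\sigma$. Then $G=G\circ\Pi$ on $\{\theta\ge1/2\}$.

\emph{Step 3.} Put
\[
h_j:=C\chi_{\{\theta>1/2\}}\,h_{j-1}\circ\Pi+C\sum_{\dim\sigma=j}\chi_{\sigma\cap\{\theta<3/4\}}\,H_\sigma\circ b_\sigma.
\]
The sets in this formula form an open cover of $\Sigma_j$. By (\textbf{U}1) and (\textbf{U}2), $h_j$ is an upper gradient of $G|_{\Sigma_j}$. For a $j$-simplex $\sigma$, the image of $\lambda_\sigma$ under $\Pi$ is the average of the measures $\lambda_\tau$ over its facets $\tau$. On $\Sigma_{j-1}$ we have $h_j=Ch_{j-1}$. This gives the first part of \eqref{eq:ind}.

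Let $\varepsilon_j:=\min\{\varepsilon_{j-1}/2,\,1/(4j+4)\}$. If $z_\alpha\ge1-\varepsilon_j$, then $z_*\le\varepsilon_j$. Thus $\theta(z)\ge3/4$ and $\Pi(z)_\alpha\ge1-\varepsilon_{j-1}$, so $h_j(z)=0$. The induction is complete.

\emph{Step 4.} Put $h:=h_m$ and
\[
k(z):=2\sum_{\alpha:\,z_\alpha>0}\int_0^1h((1-t)z+te_\alpha)\,dt.
\]
The segment from $z$ to $e_\alpha$ has length at most $2$, so (2) holds. The integrand vanishes for $t\ge1-\varepsilon_m$. For smaller $t$, the homothety $z\mapsto(1-t)z+te_\alpha$ maps each simplex $\sigma\ni\alpha$ into itself with Jacobian at least $\varepsilon_m^m$. By Minkowski's inequality, $\|k\|_{L_p(\lambda_\sigma)}\le C\|h\|_{L_p(\lambda_\sigma)}$, which proves (3).
\end{proof}

\begin{remark}\label{rem:fill}
The lemma remains true if $Y$ has $(\mathrm F_P)$ for some $P>p$ in place of $(\mathrm F_p)$. Indeed, the same induction gives \eqref{eq:ind} with the exponent $P$, and the $\lambda_\sigma$ are probability measures. It also remains true if $Y$ is Lipschitz $(m-1)$-connected. In that case the induction gives $h_j\le Cr_\sigma$ on $\sigma$, since each $\varphi$ is $Cr_\sigma$-Lipschitz and $H_\sigma$ can be taken constant.
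\end{remark}

\section{The retraction theorem}

In this section the following are fixed:
\begin{itemize}
\item[(\textbf{D.5.1})] $p\in(1,\infty)$, $m:=\lfloor p\rfloor$, a metric space $Z$, and a complete subspace $Y\subset Z$ with the property $(\mathrm F_p)$;
\item[(\textbf{D.5.2})] a separable metric space $M$ with the property $\mathrm N(n,c)$;
\item[(\textbf{D.5.3})] a $1$-Lipschitz mapping $u:M\to Z$.
\end{itemize}
Put $\Delta:=\dist(u,Y)$. This function is $1$-Lipschitz, and $\{\Delta=0\}=u^{-1}(Y)$. Constants depend only on $p$, $K$, $n$ and $c$.

\begin{theorem}\label{th:retr}
For every finite Borel measure $\nu$ on $M$ there are a mapping $v:M\to Y$ and an upper gradient $\Gamma\ge1$ of $v$ such that $v=u$ on $u^{-1}(Y)$,
\[
d_Z(u,v)\le\Gamma\Delta\quad\text{on }M,\qquad\text{and}\qquad\int_M\Gamma^p\,d\nu\le C\nu(M).
\]
\end{theorem}

\begin{proof}
Let $U:=\{\Delta>0\}$.

\emph{Step 1: a Whitney-type cover.} For each $l\in\mathbb Z$, intersect the layer $\{2^l\le\Delta<2^{l+1}\}$ with a partition of $M$ given by $\mathrm N(n,c)$ at the scale $s=2^l$. Denote all the nonempty pieces so obtained by $A_\alpha$, $\alpha\in\mathcal A$, and put $r_\alpha:=2^l$ for the pieces of the $l$-th layer. Define
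\[
\phi_\alpha(x):=\bigl(1-8\dist(x,A_\alpha)/r_\alpha\bigr)_+.
\]
Then $\max_\alpha\phi_\alpha=1$ on $U$.

For $x\in U$ let $B_x:=B(x,\Delta(x)/8)\subset U$. If $\phi_\alpha$ does not vanish identically on $B_x$, then $\dist(x,A_\alpha)<(\Delta(x)+r_\alpha)/8$. Since $\Delta$ is $1$-Lipschitz, this gives
\begin{equation}\label{eq:r}
\Delta(x)/3<r_\alpha<2\Delta(x),\qquad \dist(x,A_\alpha)<r_\alpha/2.
\end{equation}
There are at most three possible values of $r_\alpha$, and for each of them at most $n$ indices. So at most $3n$ of the functions $\phi_\alpha$ are nonzero on $B_x$. Since $U$ is separable, $\mathcal A$ is countable.

Choose $y_\alpha\in Y$ at distance less than $2r_\alpha$ from some point of $u(A_\alpha)$. Then
\begin{equation}\label{eq:y}
d_Z(u(x),y_\alpha)\le(c+3)r_\alpha\le C\Delta(x)\quad\text{if }\phi_\alpha(x)>0.
\end{equation}
Let $\Sigma$ be the complex whose simplices are the sets $\sigma\subset\mathcal A$ of at most $m+1$ elements such that the $\phi_\alpha$, $\alpha\in\sigma$, are all positive at some point. By \eqref{eq:y}, (\textbf{D.4.3}) holds. Let $G,h,k$ be given by Lemma \ref{lem:fill}.

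\emph{Step 2: a random mapping into $\Sigma$.} Let $\xi_\alpha$, $\alpha\in\mathcal A$, be independent and uniformly distributed on $[0,1]$. For $x\in U$ define
\begin{gather*}
s_\alpha(x):=4\phi_\alpha(x)+\xi_\alpha,\qquad \tau(x):=\min\bigl\{t\ge2:\ \#\{\alpha:s_\alpha(x)>t\}\le m+1\bigr\},\\
w_\alpha(x):=(s_\alpha(x)-\tau(x))_+,\qquad W(x):=\sum_\alpha w_\alpha(x).
\end{gather*}
At most $m+1$ of the numbers $w_\alpha(x)$ are positive, and $w_\alpha(x)>0$ implies $\phi_\alpha(x)>0$. Also $W\le3(m+1)$. Thus $\Psi:=w/W$ maps the open set $\{W>0\}$ into $\Sigma$.

By \eqref{eq:r}, all $s_\alpha$ are $C/\Delta(x)$-Lipschitz on $B_x$. The same is then true of $\tau$, of $w$ as a mapping into $\ell_1(\mathcal A)$, and of $W$. Hence $\Psi$ is locally Lipschitz and
\begin{equation}\label{eq:lip}
\lip\Psi\le\frac C{\Delta W}\quad\text{on }\{W>0\}.
\end{equation}

\emph{Step 3: the distribution of $\Psi(x)$.} Fix $x\in U$ and omit it from the notation. We claim that $W>0$ almost surely, and that for each simplex $\sigma$ and each Borel function $F\ge0$ on $\sigma$,
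\begin{equation}\label{eq:law}
\mathbb E\bigl[W^{-p}F(\Psi);\ \supp w=\sigma\bigr]\le C\int_\sigma F\,d\lambda_\sigma.
\end{equation}

Almost surely the finitely many $s_\alpha$ with $\phi_\alpha>0$ are distinct. If $\tau>2$, then at least $m+2$ of them are $\ge\tau$, by the minimality of $\tau$. Hence exactly $m+1$ of them exceed $\tau$. If $\tau=2$, then $W\ge2$, because $\max_\alpha s_\alpha\ge4$. So almost surely $W>0$, and $W\ge2$ unless $\supp w$ has $m+1$ elements.

Let $j:=\dim\sigma$. On the event $\supp w=\sigma$, all $s_\alpha$ with $\alpha\in\sigma$ exceed $\tau$. Therefore $\tau$ equals
\[
\tau_\sigma:=\min\bigl\{t\ge2:\ \#\{\beta\notin\sigma:s_\beta>t\}\le m-j\bigr\},
\]
which depends only on the $\xi_\beta$ with $\beta\notin\sigma$. Conditionally on these, the vector $(s_\alpha-\tau_\sigma)_{\alpha\in\sigma}$ has density at most $1$ in $\R^{j+1}$. In the coordinates $(W,\Psi)$, Lebesgue measure on $(0,\infty)^{j+1}$ is $(j!)^{-1}W^j\,dW\,d\lambda_\sigma(\Psi)$. So the left side of \eqref{eq:law} is at most
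\[
\int_{W_0}^{3(m+1)}W^{j-p}\,dW\ \int_\sigma F\,d\lambda_\sigma,
\]
where $W_0=2$ if $j<m$ and $W_0=0$ if $j=m$. The first integral is finite because $p<m+1$. This proves \eqref{eq:law}.

\emph{Step 4: definition of $v$ and $\Gamma$.} On $\{\Delta=0\}$ put $v:=u$ and $\Gamma:=1$. On $U\cap\{W=0\}$ let $v$ be any fixed point of $Y$, and put $\Gamma:=\infty$. On $\{W>0\}$ put
\[
v:=G\circ\Psi,\qquad \Gamma:=\frac{C_1}{W}\Bigl(1+\frac{h(\Psi)+k(\Psi)}{\Delta}\Bigr).
\]
Take $C_1$ large. Then $\Gamma\ge1$. By \eqref{eq:lip} and (\textbf{U}2), $\Gamma$ is an upper gradient of $v$ on $\{W>0\}$. By \eqref{eq:y} and Lemma \ref{lem:fill}(2), $d_Z(u,v)\le k(\Psi)+C\Delta$ on $\{W>0\}$, and hence
\begin{equation}\label{eq:close}
d_Z(u,v)\le\Gamma\Delta\quad\text{on }M.
\end{equation}

For $x\in U$ there are at most $2^{3n}$ possible supports $\sigma$ of $w(x)$, and each has $r_\sigma<2\Delta(x)$. Thus \eqref{eq:law} and Lemma \ref{lem:fill}(3) give
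\[
\mathbb E\,\Gamma(x)^p\le C\quad\text{for every }x\in M.
\]
The function $\Gamma$ is jointly Borel in $(x,\xi)$. By Fubini's theorem we can fix $\xi$ so that $\int\Gamma^p\,d\nu\le C\nu(M)$.

\emph{Step 5: $\Gamma$ is an upper gradient of $v$ on $M$.} Let $\gamma:[0,T]\to M$, $T>0$, be parametrized by arc length, with $\int_0^T\Gamma(\gamma(t))\,dt<\infty$.

The curve does not meet $U\cap\{W=0\}$. Indeed, if $\gamma(t_*)$ belonged to this set, then $W(\gamma(t))\le C_*|t-t_*|$ near $t_*$ for some $C_*$, and $\Gamma\circ\gamma$ would not be integrable. So if $\gamma$ lies in $U$, the required inequality follows from Step 4.

Otherwise let $t_0$ and $t_1$ be the first and last times at which $\Delta(\gamma(t))=0$. Since $v=u$ at these two points and $\Gamma\ge1$,
\[
d_Y(v(\gamma(t_0)),v(\gamma(t_1)))\le t_1-t_0\le\int_{t_0}^{t_1}\Gamma(\gamma(t))\,dt.
\]
Suppose $t_0>0$. For $t<t_0$ we have $\Delta(\gamma(t))\le t_0-t$. Step 4, \eqref{eq:close} and the Lipschitz property of $u$ give
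\[
d_Y(v(\gamma(0)),v(\gamma(t_0)))\le\int_0^t\Gamma(\gamma(t'))\,dt'+\bigl(\Gamma(\gamma(t))+1\bigr)(t_0-t).
\]
Since $\Gamma\circ\gamma$ is integrable, the last term tends to zero along some sequence $t\uparrow t_0$. The interval $[t_1,T]$ is treated in the same way. Adding the three estimates finishes the proof.
\end{proof}

\begin{remark}\label{rem:retr}
The property $(\mathrm F_p)$ was used only through the conclusion of Lemma \ref{lem:fill}. Theorem \ref{th:retr} therefore holds also under either hypothesis of Remark \ref{rem:fill}.
\end{remark}

\section{The quadratic isoperimetric inequality}

In this section $Y$ is a complete metric space and $\mathbb D\subset\mathbb C$ is the unit disc. We use the following standard facts about the class $W^{1,2}(\Omega;Y)$ on planar domains; see \cite[Sections 3, 4]{LW}, \cite[Section 1.12]{KS} and \cite[Chapter 7]{HKST}.
\begin{itemize}
\item A mapping $u$ of this class has an approximate metric derivative $s_z$ almost everywhere. It is a seminorm, and it obeys the chain rule under diffeomorphisms of the domain.
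\item Put $|s|:=\max_{|e|=1}s(e)$. A suitable representative of $u$ satisfies $\cE_2(u)^2=\int|s_z|^2\,dz$. Conversely, mappings of finite energy belong locally to $W^{1,2}$.
\item Mappings with equal traces on a circle can be glued along it.
\end{itemize}
The area is $\Area(u):=\int J(s_z)\,dz$. Here $J(s)$ is $\pi$ divided by the Lebesgue measure of $\{s\le1\}$, and $J(s):=0$ for degenerate $s$. Note that $J(s)\le|s|^2$.

\begin{proposition}\label{prop:dehn}
Condition {\rm(\textbf{F}2)} with $p=2$ holds if and only if $Y$ has a quadratic isoperimetric inequality.
\end{proposition}

\begin{proof}
\emph{Step 1: change of parameter.} Let $\varphi:\Sph^1\to Y$ have finite energy and length $\ell>0$. Then $\ell\le C\cE_2(\varphi)$. Write $\varphi(e^{it})=c(e^{i\psi(t)})$, where $c$ has constant speed, $\psi$ is nondecreasing, $\psi(0)=0$ and $\psi(t+2\pi)=\psi(t)+2\pi$. The homotopy
\[
(\lambda,t)\mapsto c\bigl(e^{i((1-\lambda)t+\lambda\psi(t))}\bigr),\qquad0\le\lambda\le1,
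\]
defines a mapping of an annulus that joins $c$ to $\varphi$. It has zero area, and its energy is at most $C\cE_2(\varphi)$.

\emph{Step 2: necessity.} If (\textbf{F}2) holds, then $c$ bounds a disc of energy at most $C\ell$, hence of area at most $C\ell^2$. Attaching the annulus of Step 1 gives a disc of the same area with trace $\varphi$.

\emph{Step 3: a good conformal structure.} Conversely, let $u\in W^{1,2}(\mathbb D;Y)$ have trace $c$ and area at most $C\ell^2$. Put $u(z):=c(z/|z|)$ for $|z|>1$. For $z\in\mathbb D$ consider the norms
\[
N_z(e):=s_z(e)+\eta(1+|s_z|)|e|.
\]
By dominated convergence, $\int_{\mathbb D}J(N_z)\,dz\le C\ell^2$ for small $\eta>0$. Fix such an $\eta$. The John ellipse of $N_z$ gives a Euclidean norm $a(z)|e+b(z)\bar e|$ between $N_z$ and $\sqrt2N_z$. The functions $a,b$ are measurable, $\|b\|_\infty<1$, and $a^2(1-|b|^2)\le2J(N_z)$. Consequently the quantity
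\[
\mathcal I(b):=\int_{\mathbb D}(1-|b(z)|^2)\max_{|e|=1}\frac{s_z(e)^2}{|e+b(z)\bar e|^2}\,dz
\]
is at most $C\ell^2$. By dominated convergence again, there is $\tilde b\in C_c^\infty(\mathbb D)$ with $\|\tilde b\|_\infty\le\|b\|_\infty$ and $\mathcal I(\tilde b)\le C\ell^2$.

\emph{Step 4: sufficiency.} Let $\zeta$ be the solution of $\bar\partial\zeta=\tilde b\,\partial\zeta$ with $\zeta(z)=z+O(1/z)$ at infinity. It is a smooth diffeomorphism of $\mathbb C$, conformal outside $\mathbb D$ \cite[Chapter 5]{AIM}. By the chain rule, the squared energy of $u\circ\zeta^{-1}$ on $\zeta(\mathbb D)$ equals $\mathcal I(\tilde b)$.

By the area theorem, $|\zeta(z)-z|\le C/|z|$ and $|\zeta'(z)-1|\le C/|z|^2$ for $|z|\ge2$. Take a large absolute constant $R$, and cut off $\zeta(z)-z$ in the annulus $R\le|z|\le2R$. We obtain a mapping $\tilde\zeta$ equal to $\zeta$ for $|z|\le R$ and to the identity for $|z|\ge2R$, whose differential is within $1/2$ of the identity for $|z|\ge R$. Being a proper local diffeomorphism of $\mathbb C$, it is a diffeomorphism.

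Outside $\mathbb D$ the distortion of $\tilde\zeta$ is bounded by an absolute constant. Hence $u\circ\tilde\zeta^{-1}$ has energy at most $C\ell$ on the disc of radius $2R$, and its boundary values are $c$. Rescale this disc to radius $1/4$, attach the annulus of Step 1 on $1/4\le|z|\le1/2$, and continue by $\varphi(z/|z|)$. By Remark \ref{rem:rep}, the resulting mapping has a representative of energy at most $C\cE_2(\varphi)$ on $\mathbb B^2$ that equals $\varphi(z/|z|)$ at every point with $|z|\ge1$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th:main}]
Whenever we apply Theorem \ref{th:metric} to a function $g$, we may assume $\|g\|_p>0$ after adding a small multiple of the characteristic function of a ball.

\emph{Step 1: proof of \eqref{eq:direct}.} Let $u$ extend $f$ and have an upper gradient $g\in L_p$. With $\omega$ from Theorem \ref{th:metric},
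\begin{equation}\label{eq:point}
d_Y(u(x),u(y))\le d_\omega(x,y)\le C\rho_\omega(x,y)\quad\text{for all }x,y\in X.
\end{equation}
Hence $\cN_p(f)\le C\|\omega\|_p\le C\|g\|_p$.

\emph{Step 2: {\rm(iii)} implies {\rm(iv)}.} Let $g$ be an upper gradient of $u$ with $\|g\|_p<E$, and let $\omega$ be given by Theorem \ref{th:metric}. Then $u$ is $1$-Lipschitz on $M:=(X_\omega,d_\omega)$. Let $\Delta:=\dist(u,Y)$. By Remark \ref{rem:M},
\[
\nu:=\Bigl(\frac{\omega^p}{\|\omega\|_p^p}+\frac{\Delta^p}{\|\Delta\|_p^p}\Bigr)\mu\big|_{X^0}
\]
is a Borel measure on $M$ of mass at most $2$; we omit the second term if $\|\Delta\|_p$ is $0$ or $\infty$. Let $v$ and $\Gamma$ be given by Theorem \ref{th:retr}. For $x\notin X_\omega$ put $v(x):=u(x)$ if $u(x)\in Y$, and let $v(x)\in Y$ be arbitrary otherwise.

Put $g':=\omega\Gamma$ on $X^0$ and $g':=\infty$ elsewhere. This is a Borel function on $X$ with $g'\ge\omega$ and $\|g'\|_p\le C\|\omega\|_p\le CE$. We check that it is an upper gradient of $v$. Let $\gamma$ be a nonconstant rectifiable curve with $\int_\gamma g'\,ds<\infty$. By \eqref{eq:curves} it lies in $X_\omega$. Reparametrized by $\omega$-length, it becomes a $1$-Lipschitz curve $\tilde\gamma$ in $M$. The distance between the values of $v$ at its endpoints is therefore at most
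\[
\int\Gamma(\tilde\gamma(t))\,dt=\int_\gamma\Gamma\omega\,ds\le\int_\gamma g'\,ds.
\]
Finally, $\|d_Z(u,v)\|_p\le\|\Gamma\Delta\|_p\le C\|\Delta\|_p$. In the two omitted cases this inequality is trivial.

\emph{Step 3: {\rm(iv)} implies {\rm(i)}.} Let $g\in L_p$ be admissible in \eqref{eq:N}, and take $\omega$ from Theorem \ref{th:metric}. Since $\rho_g\le\rho_\omega\le Cd_\omega$, the mapping $f$ is $C$-Lipschitz on $(S\cap X_\omega,d_\omega)$. Embed $Y$ isometrically in $Z:=\ell_\infty(Y)$. McShane's lemma, applied in each coordinate, extends $f|_{S\cap X_\omega}$ to a $C$-Lipschitz mapping $u:(X_\omega,d_\omega)\to Z$.

Put $u:=f$ on $S\setminus X_\omega$, and define $u$ arbitrarily at the remaining points. By \eqref{eq:curves}, $C\omega$ is an upper gradient of $u$. Since $S\subset u^{-1}(Y)$, condition (iv) gives an extension $v:X\to Y$ of $f$ with $\cE_p(v)\le C\|g\|_p$.

\emph{Step 4: {\rm(ii)} implies {\rm(iii)}.} Let $1\le j\le p$ and $\varphi:\Sph^{j-1}\to Y$. Put $e:=\cE_p(\varphi)$ if $j\ge2$, and $e:=d_Y(\varphi(1),\varphi(-1))$ if $j=1$; assume $e<\infty$. The image of $\varphi$ has diameter at most $Ce$. For $j\ge2$ this follows from \eqref{eq:point} on the sphere and H\"older's inequality, because $j-1<p$. In particular, we may assume $e>0$.

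Write $x=(x',x'')\in\R^j\times\R^{n-j}$, and let
\[
S:=\{1\le|x'|\le2,\ |x''|\le1\},\qquad f(x):=\varphi(x'/|x'|).
\]
Embed $Y$ in $\ell_\infty(Y)$ so that $\varphi$ takes the value $0$. Let $\eta$ be a fixed Lipschitz function equal to $1$ on $S$, with compact support in $\{x'\ne0\}$. The $\ell_\infty(Y)$-valued mapping $\eta(x)\varphi(x'/|x'|)$ extends $f$ and has energy at most $Ce$. By Step 1, $\cN_p(f)\le Ce$.

By (ii), $f$ has an extension $v:\R^n\to Y$ with an upper gradient $g$ such that $\|g\|_p\le Ce$. By Fubini's theorem there is $x''$ with $|x''|\le1$ and $\|g(\cdot,x'')\|_{L_p(\mathbb B^j)}\le Ce$. The function $g(\cdot,x'')$ is an upper gradient of $\Phi:=v(\cdot,x'')$. This gives (\textbf{F}2) when $j\ge2$. When $j=1$, $\Phi$ is a curve of length at most $Ce$ from $\varphi(-1)$ to $\varphi(1)$, which gives (\textbf{F}1).

Since (i) clearly implies (ii), the proof is complete.
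\end{proof}

\begin{proof}[Proof of Theorem \ref{th:geom}]
(1) By Remark \ref{rem:retr}, Step 2 of the preceding proof applies under either hypothesis. So $Y$ satisfies (iv), and hence (iii).

(2) This is Proposition \ref{prop:dehn}.

(3) Let $d_Y^*\in[0,\infty]$ be the induced length distance. If $g$ is an upper gradient of $u$ and $\int_\gamma g\,ds<\infty$, then $u\circ\gamma$ is a curve of length at most $\int_\gamma g\,ds$. Thus \eqref{eq:point} holds with $d_Y^*$ in place of $d_Y$, which gives one inequality.

Conversely, suppose that $d_Y^*(f(x),f(y))\le\rho_g(x,y)$ on $S$, and take $\omega$ from Theorem \ref{th:metric}. Then $f(S\cap X_\omega)$ lies in a single class $Y_0$ of points at finite $d_Y^*$-distance. The space $(Y_0,d_Y^*)$ is a complete length space, so it has $(\mathrm F_p)$ with $K=2$. By Theorem \ref{th:main}, $f|_{S\cap X_\omega}$ has an extension $v:X\to Y_0$ with an upper gradient $g'$ such that $\|g'\|_p\le C\|g\|_p$. Redefine $v:=f$ on $S\setminus X_\omega$. By \eqref{eq:curves}, $g'+\omega$ is an upper gradient of the new mapping into $(Y,d_Y)$.
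\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dual}]
Since $\rho_g(x,y)=\int\kappa(z;x,y)g(z)\,d\mu(z)$, H\"older's inequality shows that the supremum is at most $\cN_p(f)$.

For the converse we use the dual description of $L_p$-capacity \cite[Theorem 2.5.1, Corollary 2.5.2]{AH}. Let $\mathcal K(z,\zeta)\ge0$ be a kernel that is measurable in $z$ and lower semicontinuous in $\zeta$, and let $D$ be a Borel set of parameters $\zeta$. Then
\[
\inf\Bigl\{\|g\|_p:\ g\ge0,\ \int\mathcal K(z,\cdot)g(z)\,d\mu(z)\ge1\text{ on }D\Bigr\}=\sup_\Lambda\Lambda(D),
\]
where $\Lambda$ runs over the measures with compact support in $D$ such that $\|\int\mathcal K(\cdot,\zeta)\,d\Lambda(\zeta)\|_{p/(p-1)}\le1$. In \cite{AH} the parameter space is $\R^n$. The proof, by the minimax theorem and Choquet's theorem, uses only that this space is locally compact and second countable.

Take the parameter space $X\times X\times(0,\infty)$, the kernel $\mathcal K(z,(x,y,t)):=\kappa(z;x,y)/t$, and
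\[
D:=\{(x,y,t):\ x,y\in S,\ 0<t\le d_Y(f(x),f(y))\}.
\]
Replacing the open balls in the denominators of $\kappa$ by closed balls does not change $\kappa$, and Fatou's lemma then shows that $\kappa$ is lower semicontinuous in $(x,y)$. The infimum above equals $\cN_p(f)$. Given $\Lambda$, let $\pi$ be the projection of $t^{-1}\Lambda$ to $S\times S$. Then $\pi$ is admissible in the theorem, and $\Lambda(D)\le\int d_Y(f(x),f(y))\,d\pi$.
\end{proof}

\section{Examples}

In the examples $X$ is $p$-admissible and $S\subset X$ is arbitrary.

\begin{example}
Closed convex subsets of Banach spaces and complete CAT(0) spaces are Lipschitz $k$-connected for every $k$, as one sees by coning. Hence $\cT_p(f)\approx\cN_p(f)$ for these targets and all $p\in(1,\infty)$. In particular, (iv) holds for a closed subspace $Y$ of a Banach space $Z$ even when there is no Lipschitz retraction of $Z$ onto $Y$.
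\end{example}

\begin{example}
A compact $(\lfloor p\rfloor-1)$-connected Riemannian manifold is Lipschitz $(\lfloor p\rfloor-1)$-connected \cite{LS}. For such targets, (iv) recovers the energy estimate of Hardt and Lin. The Heisenberg group $\mathbb H^n$ with its Carnot--Carath\'eodory metric is Lipschitz $(n-1)$-connected \cite{WY}. So the description holds for $Y=\mathbb H^n$ and $p<n+1$.
\end{example}

\begin{example}
Let $Y$ be the universal cover of a closed Riemannian manifold whose fundamental group has at most quadratic Dehn function. By the filling theorem \cite{Br} for long loops, and by bounded geometry for short ones, $Y$ has a quadratic isoperimetric inequality. Hence $\cT_2(f)\approx\cN_2(f)$. This includes the case of Thompson's group $F$ \cite{Gu}. That group contains free abelian groups of every rank, so $Y$ has infinite Nagata dimension.
\end{example}

\begin{example}
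Let $Z$ be a Banach space, and let $\mathcal C(x)\subset Z$, $x\in S$, be nonempty compact convex sets of dimension at most $k$. \emph{There is $u:X\to Z$ of finite energy with $u(x)\in\mathcal C(x)$ on $S$ if and only if there is $g\in L_p$ such that any $2^{k+1}$ or fewer points $x_i\in S$ admit $y_i\in\mathcal C(x_i)$ with $\|y_i-y_j\|\le\rho_g(x_i,x_j)$.}

Necessity follows from \eqref{eq:point}. For sufficiency we use the theorem of Fefferman and Shvartsman \cite{FS}: on any metric space, if all subsets of at most $2^{k+1}$ points admit $1$-Lipschitz selections, then there is a $C(k)$-Lipschitz selection. Apply it on $(S\cap X_\omega,Cd_\omega)$, and choose the values on $S\setminus X_\omega$ arbitrarily in $\mathcal C(x)$. The resulting selection $f$ satisfies $\|f(x)-f(y)\|\le C\rho_\omega(x,y)$ on $S$, and it extends by Theorem \ref{th:main}.
\end{example}

\end{document}
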